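\documentclass[11pt,a4paper]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[pdfborder={0 0 0}]{hyperref}

\DeclareMathOperator{\cost}{Cost}
\DeclareMathOperator{\dens}{dens}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Barr}{Bar}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[lem]{Definition}
\newtheorem{exa}[lem]{Example}
\newtheorem{rem}[lem]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\bone}{b_1^{(2)}}

\title[Cost vs.\ the first $L^2$-Betti number]{Cost vs.\ the first
$L^2$-Betti number for groups with the Haagerup property}
\author{Claude}
\date{Autonomous unpublished manuscript}

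\begin{document}

\begin{abstract}
  We prove that every infinite finitely generated group with the
  Haagerup property has cost equal to its first $L^2$-Betti number
  plus~$1$. The formula extends to groups that have the Haagerup
  property relative to subgroups of cost~$1$.
\end{abstract}
\maketitle

\section{Introduction}

Actions on probability spaces make it possible to count the generators
of a group~$\Gamma$ fractionally. The resulting invariant is the
cost~$\cost\Gamma$: the infimal average number of edges per vertex
needed to connect~$\Gamma$ by a random graph with invariant law
(Section~\ref{sec:cost}). Its linear counterpart is the first
$L^2$-Betti number (Section~\ref{sec:dim}), and a geometric
counterpart is the integral foliated simplicial
volume~$\|M\|_{\mathcal F}$ of a manifold~$M$. These invariants are
ordered as follows:

\begin{thm}[{\cite[Corollaire~3.23]{gaboriaul2},
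      \cite[Theorem~1.2]{loeh}}]\label{thm:known}
  Every countably infinite group~$\Gamma$ satisfies
  \[ \bone(\Gamma) \leq \cost\Gamma - 1. \]
  If $\Gamma$ is the fundamental group of an oriented closed connected
  manifold~$M$, then also $\cost\Gamma - 1 \leq \|M\|_{\mathcal F}$.
\end{thm}

The second inequality can be strict. Gaboriau asked whether the first
one is always an equality~\cite{gaboriaul2}, and this has become a
central problem of measured group theory. Hutchcroft and Pete proved
equality for groups with property~(T)~\cite{hp}. We prove it at the
opposite end of the spectrum, for groups that admit a metrically
proper isometric action on a Hilbert space:

\begin{thm}[cost formula]\label{mainthm}
  Let $\Gamma$ be an infinite finitely generated group with the
  Haagerup property. Then
  \[ \cost\Gamma - 1 = \bone(\Gamma). \]
\end{thm}

No assumption is made on torsion, on finite quotients, on finite
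presentability, or on the value of~$\bone(\Gamma)$. The theorem
applies, for instance, to all infinite finitely generated subgroups of
\begin{itemize}
\item groups acting metrically properly on CAT(0) cube
  complexes~\cite{nr,ccjjv},
\item Coxeter groups~\cite{bjs},
\item $\mathrm{GL}_2(K)$, where $K$ is any field~\cite{ghw},
\item discrete subgroups of $\mathrm{SO}(n,1)$ and
  $\mathrm{SU}(n,1)$~\cite{ccjjv},
\item $C'(1/6)$ small cancellation groups, including infinitely
  presented ones~\cite{ao}.
\end{itemize}

In fact, the action on Hilbert space may fail to be proper, as long as
the failure is accounted for by cheap subgroups. Here, a countably
infinite group is \emph{cheap} if its cost is~$1$.

\begin{defi}[relative Haagerup property]\label{def:rel}
  A \emph{displacement function} on a group~$\Gamma$ is a function of
  the form $\psi(\gamma) = \|\gamma\cdot 0\|^2$ for an affine
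  isometric action of~$\Gamma$ on a real Hilbert space. We say that
  $\Gamma$ has the \emph{Haagerup property relative to cheap
  subgroups} if there is a displacement function~$\psi$ such that each
  set $\{\gamma\in\Gamma \mid \psi(\gamma)\leq r\}$ is contained in a
  finite product~$A_1\cdots A_n$ in which every factor is a finite
  subset or a cheap subgroup of~$\Gamma$. The factors may depend
  on~$r$.
\end{defi}

The Haagerup property is the case in which all factors are finite.
Thus Theorem~\ref{mainthm} is a special case of the following:

\begin{thm}[relative cost formula]\label{relthm}
  Let $\Gamma$ be an infinite finitely generated group that has the
  Haagerup property relative to cheap subgroups. Then
  $\cost\Gamma - 1 = \bone(\Gamma)$.
\end{thm}

\begin{cor}
  Let $\Gamma$ be an infinite finitely generated group that acts with
  finitely many orbits of edges on a CAT(0) cube complex. If every
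  vertex stabiliser is finite or cheap (for example, amenable or
  Kazhdan), then $\cost\Gamma - 1 = \bone(\Gamma)$.
\end{cor}
\begin{proof}
  Let $v_1,\dots,v_m$ represent the orbits of vertices, and let $A$ be
  the union of their stabilisers. The edge path distance
  $\psi(\gamma) := d(v_1,\gamma\cdot v_1)$ is a displacement
  function~\cite{nr,ccjjv}. There is a finite set~$T\subset\Gamma$
  containing~$1$ such that every neighbour of a~$v_i$ lies in
  $A T\cdot\{v_1,\dots,v_m\}$. By induction, every vertex within
  distance~$r\in\N$ of~$v_1$ lies in
  $(AT)^r\cdot\{v_1,\dots,v_m\}$. Hence $\psi(\gamma)\leq r$ implies
  $\gamma\in(AT)^rA$, and Theorem~\ref{relthm} applies.
\end{proof}

L\"oh asked whether aspherical manifolds with vanishing simplicial
volume have cheap fundamental group, and observed that the cost
formula and the Singer conjecture together would imply
this~\cite[Question~1.5, Remark~1.6]{loeh}. For the groups considered
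here, the first ingredient is now available:

\begin{cor}\label{cor:mfd}
  Let $M$ be an oriented closed connected aspherical manifold of
  positive dimension whose fundamental group~$\Gamma$ has the Haagerup
  property relative to cheap subgroups. Then $\Gamma$ is cheap if and
  only if $\bone(M) = 0$. In particular, $\Gamma$ is cheap if $M$ is
  K\"ahler of complex dimension at least~$2$.
\end{cor}
\begin{proof}
  The group~$\Gamma$ is infinite and $\bone(M)=\bone(\Gamma)$, so the
  first part follows from Theorem~\ref{relthm}. A K\"ahler group with
  non-zero first $L^2$-Betti number is commensurable, up to finite
  kernels, to a surface group~\cite{gromov}. This is impossible if $M$
  is aspherical of real dimension at least~$4$.
\end{proof}

For such manifolds, L\"oh's question thus becomes the degree~$1$ case
of Gromov's question whether vanishing simplicial volume forces
vanishing $L^2$-Betti numbers. A recent preprint gives a proof of the
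Singer conjecture in dimension~$4$~\cite{oaisinger}. Granting that
result, every $4$-manifold as in Corollary~\ref{cor:mfd} has cheap
fundamental group.

The proof of Theorem~\ref{mainthm} uses a minimal spanning forest. We
put random heights on the edges of a Cayley graph and discard every
edge whose endpoints are connected by lower edges. The density of the
remaining edges bounds the cost from above, and each remaining edge is
the lowest edge of a cut. Our heights come from a Gaussian field whose
law hardly changes when a suitable \emph{proper} function is added. We
may therefore assume that the heights tend to infinity along these
cuts. Within a bounded range of heights the cuts are then finite, and
so they can be counted by von Neumann dimension. As a by-product, we
obtain a combinatorial formula for von Neumann dimensions over groups
with the Haagerup property, which shows that von Neumann ranks are
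invariant under all field automorphisms of~$\C$
(Theorem~\ref{linthm}, Corollary~\ref{cor:galois}).

Besides Kazhdan groups, the cost formula was known for treeable
groups~\cite{gaboriaucost,gaboriaul2}, for many families of cheap
groups, for one-relator groups~\cite{pw}, and for few-relator random
groups~\cite{des}. Kielak's fibring theorem gives it for virtually
RFRS groups with~$\bone=0$~\cite{kielak}; our random heights play the
role of his characters.

Several of our tools have precedents. Poulin and Wr\'obel discard
edges that are extremal in a relation, and stop the resulting
recursion at sparse level sets~\cite{pw}; Lemma~\ref{lem:descent} is
the same device for a random order. Minimal spanning forests with
independent labels were related to cost by Lyons, Peres, and
Schramm~\cite{lps}. Lemma~\ref{lem:triangular} is a form of the
monotone labelling method of Bordenave, Sen, and Vir\'ag~\cite{bsv}.
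The proper function in Lemma~\ref{lem:tilt} is built as by Akemann and
Walter~\cite{aw}, and it is used in the manner of Mermin--Wagner
arguments~\cite{pfister}. A different probabilistic use of the
Haagerup property is due to Mukherjee and Recke~\cite{mr}.

\begin{rem}
  We do not settle Gaboriau's question for all groups, nor L\"oh's
  question for all manifolds. Moreover, our results concern the
  infimum over all free actions and do not compute the cost of a
  prescribed action. This distinction matters in view of the recently
  announced group without fixed price~\cite{oaiprice}.
\end{rem}

\subsection*{Organisation of this article}

Section~\ref{sec:cost} bounds cost in terms of random height functions
and prepares the treatment of cheap subgroups. Section~\ref{sec:dim}
relates height functions to von Neumann dimension. The Gaussian
heights and the key estimate are in Section~\ref{sec:gauss}.
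Theorem~\ref{relthm} is proved in Section~\ref{sec:proof}, and its
linear version in Section~\ref{subsec:linear}.

\section{Cost}\label{sec:cost}

Throughout, $\Gamma$ is a countable group. For background on cost we
refer to the literature~\cite{gaboriaucost,km}.

\subsection{Invariant random graphs}

A \emph{standard $\Gamma$-space} is a standard Borel probability space
with a measure preserving $\Gamma$-action. An \emph{invariant random}
object is an equivariant measurable map defined on such a space. We
freely replace the space by extensions, and we write $\Prob$ and~$\Ex$
for probability and expectation.

Let $E$ be a countable free $\Gamma$-set and let $E_0$ be a set of
orbit representatives. The \emph{density} of an invariant random
subset~$B\subset E$ is
\[ \dens B := \sum_{e\in E_0} \Prob(e\in B). \]
We let $\Gamma$ act on the first coordinate of $\Gamma\times\Gamma$
and view $(\gamma,g)$ as an edge from $\gamma$ to~$\gamma g$. An
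\emph{invariant random graph} is an invariant random subset
of~$\Gamma\times\Gamma$. If $S$ is a finite generating set not
containing~$1$, then $\Gamma\times S$ is the edge set of the Cayley
graph.

The cost of~$\Gamma$ is the infimum of the costs of the graphings of
the orbit relations of essentially free standard $\Gamma$-spaces. On
such a space~$X$, a family of partial translations
$A_g\ni x\mapsto g^{-1}\cdot x$ corresponds to the invariant random
graph $x\mapsto\{(\gamma,g)\mid\gamma^{-1}\cdot x\in A_g\}$. The cost
of the family is the density of the graph, and the family generates
the orbit relation if and only if the graph is almost surely
connected. Since freeness can be achieved by taking a product with a
Bernoulli shift, we have~\cite[Proposition~29.5]{km}
\begin{equation}\label{eq:cost}
  \cost\Gamma \leq \dens\omega
\end{equation}
for every almost surely connected invariant random graph~$\omega$.

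\subsection{Landscapes and slabs}

From now on, $E$ denotes a non-empty free $\Gamma$-set with finitely
many orbits.

\begin{defi}[landscape]
  A \emph{landscape} on~$E$ is an invariant random element~$U$ of the
  space~$\R^E/\R$ of real functions modulo constants. For $e\in E$ we
  write
  \[ E_{<e} := \{ f\in E \mid U(f) < U(e)\}. \]
\end{defi}

Only differences of values of~$U$ are defined. The following lemma
allows us to work in bounded ranges of heights nevertheless.

\begin{lem}[slabs]\label{lem:slabs}
  Let $U$ be a landscape on~$E$. On an extension of the underlying
  $\Gamma$-space, there is for each $k\in\N$ an invariant random
  partition of~$E$, whose classes we call \emph{$k$-slabs}, such that
  almost surely:
  \begin{enumerate}
  \item Every $k$-slab is contained in a $(k+1)$-slab.
  \item If $e$ and $f$ lie in the same $k$-slab, then
    $|U(e)-U(f)| < 2^k$.
  \item Every finite subset of~$E$ lies in a single $k$-slab for
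    large~$k$.
  \end{enumerate}
\end{lem}
\begin{proof}
  Choose a representative of~$U$ and an independent Haar distributed
  element $(\theta_k)_k$ of the compact group
  $\varprojlim_k \R/2^k\Z$. Cut $\R$ into half-open intervals at the
  points of $\theta_k + 2^k\Z$, and take their preimages under~$U$.
  Haar measure is translation invariant, so the conditional law of
  these partitions does not depend on the representative. Hence their
  joint law with the given $\Gamma$-space is invariant.
  Properties~(1) and~(2) are clear. Given~$U$, the probability that
  $e$ and~$f$ lie in different $k$-slabs is at most
  $2^{-k}\cdot|U(e)-U(f)|$. Together with~(1), this gives~(3).
\end{proof}

\begin{lem}[descent]\label{lem:descent}
  Let $E=\Gamma\times S$ be the edge set of a Cayley graph, let $U$ be
  a landscape on~$E$, and let $\omega$ be an invariant random graph
  defined on the same $\Gamma$-space. Let $B$ be the set of all
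  $e\in E$ whose endpoints are not connected in $E_{<e}\cup\omega$.
  Then
  \[ \cost\Gamma \leq \dens B + \dens\omega. \]
\end{lem}
\begin{proof}
  Let $B_k$ be the set of all $e\in E$ whose endpoints cannot be
  connected using $\omega$ and those edges~$f$ in the $k$-slab of~$e$
  that satisfy $U(f)\leq U(e)-2^{-k}$. Because paths are finite, the
  sets~$B_k$ decrease to~$B$ almost surely. Thus
  $\dens B_k\to\dens B$, and by~\eqref{eq:cost} it suffices to show
  that $B_k\cup\omega$ is connected.

  If it is not, then there is an edge $e_0\in E$ whose endpoints are
  not connected in~$B_k\cup\omega$. In particular, $e_0\notin B_k$. A
  path witnessing this must contain an edge~$e_1$ whose endpoints are
  not connected in $B_k\cup\omega$ either. This edge lies in the
  $k$-slab of~$e_0$ and satisfies $U(e_1)\leq U(e_0)-2^{-k}$. After
  $4^k$ such steps we contradict Lemma~\ref{lem:slabs}(2).
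\end{proof}

\subsection{Cheap subgroups and finite cuts}

The next two lemmas are needed only for the relative version. The
first says that cosets of a cheap subgroup can be coned off at
negligible cost.

\begin{lem}[hubs]\label{lem:hubs}
  Let $H\subset\Gamma$ be a cheap subgroup and let $\varepsilon>0$.
  There are an invariant random subset $Z\subset\Gamma$ and an
  invariant random graph~$\zeta$ with $\dens\zeta<\varepsilon$ such
  that, almost surely, for every coset~$\gamma H$ the set
  $Z\cap\gamma H$ is non-empty and lies in one component of~$\zeta$.
\end{lem}
\begin{proof}
  Take an essentially free standard $H$-space $(Y,\nu)$ whose orbit
  relation~$R$ has cost less than $1+\varepsilon/2$. As $H$ is
  infinite, $R$ has a complete section~$A$ with
  $\nu(A)<\varepsilon/2$~\cite[Lemma~6.7]{km}. The induction
  formula~\cite[Proposition~II.6]{gaboriaucost} gives
  \[ \cost_{\nu|_A}(R|_A) = \cost_\nu R - \nu(Y\setminus A)
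     < \varepsilon. \]
  A graphing of~$R|_A$ of cost less than~$\varepsilon$ corresponds to
  an $H$-invariant random graph on~$H$ of density less
  than~$\varepsilon$ that connects the non-empty set
  $\{h\in H\mid h^{-1}\cdot y\in A\}$. Place independent copies of
  this set and this graph on the cosets~$\gamma H$. By $H$-invariance
  the resulting law does not depend on the coset representatives, and
  so it is $\Gamma$-invariant.
\end{proof}

The second lemma combines sprinkling, in the spirit of Hutchcroft and
Pete~\cite[Section~3]{hp}, with Bowditch's notion of a fine
graph~\cite{bowditch}. Graphs may have multiple edges and vertices of
infinite degree. An edge \emph{leaves} a set of vertices if exactly
one of its endpoints belongs to the set.

\begin{lem}[finite cuts]\label{lem:cut}
  Let $G$ be a countable graph, let $\Lambda$ be a set of edges, and
  let $\Delta$ be a connected subgraph of finite diameter containing
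  the vertices $x$ and~$y$. Let $\eta$ contain each edge of~$G$
  independently with probability~$\varepsilon>0$. Suppose that, with
  positive probability, $x$ and~$y$ are not connected
  in~$\Lambda\cup\eta$.

  Then there is a set~$A$ of vertices with $x\in A$ and $y\notin A$
  that is left by no edge of~$\Lambda$ and by only finitely many edges
  of~$\Delta$.
\end{lem}
\begin{proof}
  Call two vertices equivalent if they are almost surely connected
  in~$\Lambda\cup\eta$. This is a deterministic equivalence relation.
  By countability, almost surely all equivalent pairs are connected
  simultaneously. Let $Q$ be obtained from~$\Delta$ by identifying
  equivalent vertices and deleting loops. Then $Q$ is connected, has
  finite diameter, and $[x]\neq[y]$.

  We claim that two distinct vertices of~$Q$ are joined by only
  finitely many simple paths of any given length. Otherwise, let
  $\ell$ be minimal such that some $a\neq b$ are joined by infinitely
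  many simple paths of length~$\ell$. No edge lies on infinitely many
  of these paths. Indeed, infinitely many of them would then traverse
  it in the same position and direction, and their initial or their
  final segments would contradict the minimality of~$\ell$. We can
  therefore select infinitely many pairwise edge-disjoint paths of
  length~$\ell$ from $a$ to~$b$. Almost surely, one of them is
  contained in~$\eta$. So the vertices in~$a$ are equivalent to those
  in~$b$, which is a contradiction.

  Let $T$ be a breadth-first spanning tree of~$Q$; it has finite
  diameter~$d$. Let $g$ be an edge on the path in~$T$ from $[x]$
  to~$[y]$, and let $T_x\ni[x]$ and $T_y\ni[y]$ be the components
  of~$T-g$. Every edge of~$Q$ between $T_x$ and~$T_y$ extends, inside
  $T_x$ and~$T_y$, to a simple path of length at most~$2d+1$ between
  the endpoints of~$g$. Different edges give different paths, so there
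  are only finitely many such edges. Let $A$ be the union of the
  equivalence classes that are vertices of~$T_x$. Only finitely many
  edges of~$\Delta$ leave~$A$. No edge of~$\Lambda$ does, because its
  endpoints are equivalent.
\end{proof}

\section{Von Neumann dimension}\label{sec:dim}

\subsection{Random subspaces}

We write $\C[E]\subset\ell^2(E)$ for the finitely supported functions.
The pairing $\langle w,v\rangle=\sum_f w(f)\overline{v(f)}$ also makes
sense for $v\in\C[E]$ and arbitrary $w\colon E\to\C$. The
\emph{dimension} of an invariant random closed subspace
$L\subset\ell^2(E)$ with orthogonal projection~$P_L$ is
\[ \dim L := \sum_{e\in E_0}\Ex\,\langle P_L\delta_e,\delta_e\rangle. \]
It is monotone, it is continuous along monotone sequences, and it
satisfies $\dim L+\dim L^\perp=|E_0|$. For deterministic~$L$, this is
the von Neumann dimension over~$\Gamma$. Orthogonal complements are
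always taken in~$\ell^2(E)$.

\begin{exa}[{\cite[Section~10.8]{lp}}]\label{exa:betti}
  Let $\Gamma$ be infinite, let $E=\Gamma\times S$ be the edge set of
  a Cayley graph, and let $V\subset\C[E]$ be the space of finitely
  supported $1$-cycles. Then $V^\perp$ consists of the square-summable
  coboundaries of functions on~$\Gamma$, and
  \[ \dim V^\perp = 1+\bone(\Gamma). \]
\end{exa}

\begin{lem}[triangular families]\label{lem:triangular}
  Let $U$ be a landscape on~$E$. On the same $\Gamma$-space, let
  $B\subset E$ be an invariant random subset and let $(w_e)_{e\in B}$
  be an invariant random family in~$\C[E]$. Suppose that $w_e(e)=1$
  and that $U(f)>U(e)$ for all other $f\in\supp w_e$. Then the closed
  span~$L$ of the family satisfies $\dim L\geq\dens B$.
\end{lem}
\begin{proof}
  Choose slabs, and exhaust $E$ by finite sets
  $F_1\subset F_2\subset\cdots$. Let $B_k$ consist of all
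  $e=\gamma\cdot e_0\in B$, where $e_0\in E_0$, with the following
  properties: $\supp w_e$ is contained in $\gamma\cdot F_k$ and in the
  $k$-slab of~$e$; all entries of~$w_e$ have modulus at most~$k$; and
  $U(f)\geq U(e)+2^{-k}$ for all $f\in\supp w_e\setminus\{e\}$. The
  sets~$B_k$ increase to~$B$ almost surely.

  The operator $T\colon\ell^2(B_k)\to L$ with $T\delta_e=w_e$ is
  bounded, because its matrix has bounded entries and boundedly many
  non-zero entries in each row and column. Its composition with the
  coordinate projection to~$\ell^2(B_k)$ has the form $1+N$, where $N$
  preserves $k$-slabs and raises heights by at least~$2^{-k}$. Hence
  $N^{4^k}=0$, and $T$ is injective. Polar decomposition yields an
  invariant random isometry $J\colon\ell^2(B_k)\to L$, which we extend
  by zero to~$\ell^2(E)$. The function
  $(e,f)\mapsto\Ex|\langle J\delta_e,\delta_f\rangle|^2$ is diagonally
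  invariant. Summing it over $(E\times E)/\Gamma$ in two ways, we get
  \[ \dens B_k
     = \sum_{e\in E_0}\Ex\|J\delta_e\|^2
     = \sum_{f\in E_0}\Ex\|J^*\delta_f\|^2
     \leq \dim L. \]
  Now let $k\to\infty$.
\end{proof}

\subsection{Barriers}

Fix a $\Gamma$-invariant linear subspace $V\subset\C[E]$.

\begin{defi}[barrier]
  Let $U\in\R^E/\R$, let $e\in E$, and let $W>0$. A
  \emph{$W$-barrier at~$e$} is a finitely supported function
  $w\in\C[E]$ such that
  \begin{itemize}
  \item $w(e)=1$ and $U(f)>U(e)$ for all other $f\in\supp w$;
  \item $\langle w,v\rangle=0$ for all $v\in V$ that are supported in
    $\{f\mid U(f)<U(e)+W\}$.
  \end{itemize}
  We write $\Barr_W(U)$ for the set of all $e\in E$ at which there is
  a $W$-barrier.
\end{defi}

\begin{rem}[measurability]\label{rem:meas}
  Let $F\ni e$ be finite, with all other elements of~$F$ higher
  than~$e$. Restricting the vectors~$v$ of the second condition to~$F$
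  gives a subspace $L_F\subset\C^F$. It depends measurably on~$U$, as
  one sees by exhausting~$E$ by finite sets. A barrier supported
  in~$F$ exists if and only if $\delta_e\notin L_F$. In that case, a
  multiple of the component of~$\delta_e$ orthogonal to~$L_F$ is such
  a barrier. For $e\in E_0$ we use the first suitable~$F$ in a fixed
  enumeration, and we extend this choice equivariantly. Thus
  $\Barr_W(U)$ and a barrier at each of its elements are equivariant
  Borel functions of~$U$.
\end{rem}

\begin{lem}[barrier estimate]\label{lem:barrier}
  Every landscape~$U$ on~$E$ satisfies
  \[ \limsup_{k\to\infty}\,\dens\Barr_{2^k}(U) \leq \dim V^\perp. \]
\end{lem}
\begin{proof}
  Choose slabs, and let $V_k$ be spanned by the elements of~$V$ that
  are supported in a single $k$-slab. These random subspaces increase
  to~$V$ almost surely. Therefore $\dim V_k^\perp\to\dim V^\perp$.

  For $e\in\Barr_{2^k}(U)$, let $w_e$ be the barrier of
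  Remark~\ref{rem:meas}, multiplied by the indicator function of the
  $k$-slab of~$e$. This slab lies in $\{f\mid U(f)<U(e)+2^k\}$, so
  $w_e$ is orthogonal to all elements of~$V$ supported in it. It is
  also orthogonal to all vectors supported in other slabs. Thus
  $w_e\in V_k^\perp$, and Lemma~\ref{lem:triangular} gives
  $\dens\Barr_{2^k}(U)\leq\dim V_k^\perp$.
\end{proof}

\section{Gaussian landscapes}\label{sec:gauss}

Let $\psi$ be a displacement function on~$\Gamma$, and let
$p\colon E\to\Gamma$ be the equivariant map with $p(E_0)=\{1\}$. By
Schoenberg's theorem~\cite[Appendix~C]{bhv}, the left-invariant
kernels
\[ \tau_j(x,y) := \exp\bigl(-2^{-j}\cdot\psi(x^{-1}y)\bigr)
   \qquad (j\geq1) \]
on~$\Gamma$ are positive definite. Let $g_1,g_2,\dots$ be independent
centred real Gaussian fields on~$\Gamma$ with covariances
$\tau_1,\tau_2,\dots$. Let $(\xi_e)_{e\in E}$ be independent standard
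Gaussian variables, independent of these fields.

\begin{defi}[Gaussian landscape]
  The \emph{Gaussian landscape} of~$\psi$ on~$E$ is given by
  \[ U(f)-U(e) := \xi_f-\xi_e
     + \sum_{j=1}^\infty\bigl(g_j(p(f))-g_j(p(e))\bigr). \]
\end{defi}

The variance of $g_j(y)-g_j(x)$ is
$2-2\tau_j(x,y)\leq2^{1-j}\cdot\psi(x^{-1}y)$. Hence the series
converges absolutely almost surely, and it defines a landscape.

The point of using infinitely many scales is that $\sum_j1/j$ diverges
while $\sum_j1/j^2$ converges. The first fact implies that the finite,
increasing function
\[ \varrho(r) := \sum_{j=1}^\infty\frac{1-\exp(-2^{-j}\cdot r)}{j}
   \qquad (r\geq0) \]
tends to infinity with~$r$. For $e\in E$ we define
$\varphi_e\colon E\to\R_{\geq0}$ by
\[ \varphi_e(e) := 0, \qquad
   \varphi_e(f) := 1+\varrho\bigl(\psi(p(e)^{-1}p(f))\bigr)
   \quad\text{for $f\neq e$}. \]
The second fact makes a small multiple of~$\varphi_e$ almost invisible:

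\begin{lem}[tilting]\label{lem:tilt}
  Let $U$ be the Gaussian landscape of~$\psi$. For all $e\in E$, all
  $t>0$, and all Borel sets $\mathcal A\subset\R^E/\R$, we have
  \[ \bigl|\Prob(U+t\varphi_e\in\mathcal A)
       -\Prob(U\in\mathcal A)\bigr| \leq t. \]
\end{lem}
\begin{proof}
  Put $x:=p(e)$, $z_j:=g_j(x)$, and
  $g_j':=g_j-z_j\cdot\tau_j(x,\cdot\,)$. The variable~$z_j$ is
  standard Gaussian. It is uncorrelated with~$g_j'$, and hence
  independent of it. So $z:=(\xi_e,z_1,z_2,\dots)$ is a sequence of
  independent standard Gaussian variables that is independent of all
  $g_j'$ and all $\xi_f$ with $f\neq e$. For $f\neq e$ we have
  \[ U(f)-U(e) = \xi_f-\xi_e+\sum_{j=1}^\infty
     \Bigl(g_j'(p(f))-z_j\cdot\bigl(1-\tau_j(x,p(f))\bigr)\Bigr). \]
  Consequently, subtracting the vector $a:=t\cdot(1,1,1/2,1/3,\dots)$
  from~$z$ turns $U$ into~$U+t\varphi_e$.

  We have $\|a\|_2=t\sqrt{1+\pi^2/6}<2t$. By the Cameron--Martin
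  formula, the law of $z-a$ has density
  $\exp(-\sum_i a_iz_i-\|a\|_2^2/2)$ with respect to the law of~$z$,
  where $z_0:=\xi_e$. Their total variation distance is therefore that
  of two unit-variance normal distributions on~$\R$ whose means differ
  by~$\|a\|_2$. This is at most $\|a\|_2/\sqrt{2\pi}<t$.
\end{proof}

\begin{prop}[key estimate]\label{prop:key}
  Let $V\subset\C[E]$ be a $\Gamma$-invariant subspace, let $U$ be the
  Gaussian landscape of~$\psi$, and let $\delta>0$. Then there is an
  $r>0$ with the following property. Let $N\subset E$ be an invariant
  random subset such that, almost surely, for every $e\in N$ there is
  a function $w\colon E\to\C$ satisfying:
  \begin{enumerate}
  \item[(a)] $w(e)=1$, and $w$ vanishes on~$E_{<e}$;
  \item[(b)] $\langle w,v\rangle=0$ for all $v\in V$;
  \item[(c)] only finitely many $f\in\supp w$ satisfy
    $\psi(p(e)^{-1}p(f))\leq r$.
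  \end{enumerate}
  Then $\dens N\leq\dim V^\perp+\delta$.
\end{prop}

The function~$w$ need not be square-summable, and it need not be
chosen measurably.

\begin{proof}
  By Lemma~\ref{lem:barrier}, there is a $W>0$ with
  \[ \dens\Barr_W(U)\leq\dim V^\perp+\delta/2. \]
  Put $t:=\delta/(2|E_0|)$ and choose $r$ with
  $t\cdot\varrho(r)\geq W$.

  Let $e\in N$, let $w$ be as in the hypothesis, and put
  $U':=U+t\varphi_e$. By~(a), every $f\in\supp w$ satisfies
  $U(f)\geq U(e)$, and hence
  \[ U'(f)-U'(e)\geq t\cdot\varphi_e(f). \]
  The right-hand side is positive for $f\neq e$, and it exceeds~$W$ if
  $\psi(p(e)^{-1}p(f))>r$. Let $w'$ be the product of~$w$ with the
  indicator function of $\{f\mid U'(f)<U'(e)+W\}$. By~(c), $w'$ has
  finite support. By~(b), it is orthogonal to all elements of~$V$
  supported in that set. So $w'$ is a $W$-barrier at~$e$ for~$U'$.

  Lemma~\ref{lem:tilt} now gives
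  \[ \Prob(e\in N)
     \leq\Prob\bigl(e\in\Barr_W(U+t\varphi_e)\bigr)
     \leq\Prob\bigl(e\in\Barr_W(U)\bigr)+t. \]
  Summing over $e\in E_0$ finishes the proof.
\end{proof}

\section{Proof of Theorem~\ref{relthm}}\label{sec:proof}

By Theorem~\ref{thm:known}, we only have to show that
$\cost\Gamma\leq1+\bone(\Gamma)$.

\subsection{Setup}\label{subsec:setup}

We make the following choices, in this order:
\begin{itemize}
\item Let $E=\Gamma\times S$ be the edge set of a Cayley graph, with
  $E_0=\{1\}\times S$, and let $V\subset\C[E]$ be the space of
  finitely supported $1$-cycles. An edge~$f$ runs from $f^-=p(f)$
  to~$f^+$.
\item Let $\psi$ be as in Definition~\ref{def:rel}, and let $U$ be its
  Gaussian landscape on~$E$.
\item Let $\delta>0$, and let $r$ be provided by
  Proposition~\ref{prop:key}.
\item Cover $\{\psi\leq r\}$ by a product as in
  Definition~\ref{def:rel}, and let $H_1,\dots,H_m$ be the cheap
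  subgroups among its factors. (For Theorem~\ref{mainthm} we can take
  $m=0$.)
\item Let $G$ be the coned-off Cayley graph: for each~$i$ and each
  coset~$\gamma H_i$, we add a vertex and join it by \emph{cone edges}
  to all elements of the coset. Then $\{\psi\leq r\}$ lies within
  finite distance~$d$ of the vertex~$1$ in~$G$.
\item Let $\varepsilon\in(0,1)$ with
  $(|S|+2m)\cdot\varepsilon\leq\delta$. Let $\eta$ contain each edge
  of~$G$ independently with probability~$\varepsilon$, independently
  of~$U$.
\end{itemize}
We call $e\in E$ \emph{essential} if, conditionally on~$U$, there is
positive probability that its endpoints are not connected in the
subgraph $E_{<e}\cup\eta$ of~$G$. By Fubini's theorem, the set~$N$ of
essential edges is an equivariant measurable function of~$U$.

\subsection{Bounding the cost by essential edges}

\begin{lem}\label{lem:upper}
  We have $\cost\Gamma\leq\dens N+\delta$.
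\end{lem}
\begin{proof}
  For each~$H_i$ take $Z_i$ and~$\zeta_i$ from Lemma~\ref{lem:hubs},
  with $\dens\zeta_i<\varepsilon$, independently of everything else.
  Fix an enumeration of each~$H_i$. Let $\omega$ be the invariant
  random graph consisting of
  \begin{itemize}
  \item the edges in $\eta\cap E$;
  \item the edges of $\zeta_1,\dots,\zeta_m$;
  \item for each cone edge in~$\eta$ from~$\gamma$ to the
    vertex~$\gamma H_i$, the edge~$(\gamma,h)$, where $h$ is the first
    element of~$H_i$ with $\gamma h\in Z_i$.
  \end{itemize}
  Then $\dens\omega\leq(|S|+2m)\cdot\varepsilon\leq\delta$.

  If two elements of~$\Gamma$ are joined in~$\eta$ to the same cone
  vertex~$\gamma H_i$, then both are joined in~$\omega$ to
  $Z_i\cap\gamma H_i$, and so they are connected in~$\omega$. Hence,
  almost surely, the endpoints of every edge $e\in E\setminus N$ are
  connected in $E_{<e}\cup\omega$. Now apply
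  Lemma~\ref{lem:descent}.
\end{proof}

\subsection{Counting essential edges}

\begin{lem}\label{lem:count}
  We have $\dens N\leq1+\bone(\Gamma)+\delta$.
\end{lem}
\begin{proof}
  Fix a value of~$U$ and an edge $e\in N$. Let $\Delta$ be the
  subgraph of~$G$ induced by the ball of radius~$d+1$ around~$e^-$. It
  is connected and has finite diameter. Moreover, it contains every
  edge $f\in E$ with $\psi(p(e)^{-1}p(f))\leq r$, including~$e$.

  We apply Lemma~\ref{lem:cut} with $\Lambda=E_{<e}$, $x=e^-$, and
  $y=e^+$. With the resulting set~$A$ we define
  \[ w(f) := 1_A(f^-)-1_A(f^+) \qquad (f\in E). \]
  Then $w(e)=1$, and $w$ vanishes on~$E_{<e}$ because no edge
  of~$\Lambda$ leaves~$A$. As a coboundary, $w$ is orthogonal to all
  finitely supported cycles. Finally, only finitely many edges
  of~$\Delta$ lie in~$\supp w$. Thus conditions (a)--(c) of
  Proposition~\ref{prop:key} hold, and the claim follows from
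  Example~\ref{exa:betti}.
\end{proof}

\subsection{Conclusion}

Lemmas~\ref{lem:upper} and~\ref{lem:count} give
\[ \cost\Gamma\leq1+\bone(\Gamma)+2\delta. \]
Since $\delta>0$ was arbitrary, this proves Theorem~\ref{relthm}, and
with it Theorem~\ref{mainthm}.\qed

\subsection{The linear version}\label{subsec:linear}

The key estimate holds for every invariant subspace of~$\C[E]$. If
$\psi$ is proper, it computes von Neumann dimensions exactly. Given a
landscape~$U$, we call $e$ the \emph{summit} of $v\in\C[E]$ if
$v(e)\neq0$ and $\supp v\subset\{e\}\cup E_{<e}$.

\begin{thm}[dimension formula]\label{linthm}
  Let $\Gamma$ be a countable group with the Haagerup property, let
  $E$ be a free $\Gamma$-set with finitely many orbits, and let $U$ be
  the Gaussian landscape of a proper displacement function. For every
  $\Gamma$-invariant subspace $V\subset\C[E]$, the set~$B$ of summits
  of elements of~$V$ satisfies
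  \[ \dens B=\dim\overline V. \]
\end{thm}
\begin{proof}
  For every $e\in B$ choose $v_e\in V$ with summit~$e$ and $v_e(e)=1$.
  There are only countably many possible supports, so this can be done
  measurably and equivariantly. Lemma~\ref{lem:triangular}, applied
  to~$-U$, gives $\dens B\leq\dim\overline V$.

  If $e\notin B$, then $\delta_e\notin V+\C[E_{<e}]$. Hence some
  linear functional on~$\C[E]$ vanishes on $V+\C[E_{<e}]$ and takes
  the value~$1$ on~$\delta_e$. The complex conjugates of its
  coefficients form a function~$w$ satisfying (a) and~(b) of
  Proposition~\ref{prop:key}. Condition~(c) holds for every~$r$,
  because $\psi$ is proper. Therefore
  $|E_0|-\dens B\leq\dim V^\perp=|E_0|-\dim\overline V$.
\end{proof}

For the cycle space of a Cayley graph of an infinite group, the set
$E\setminus B$ is the free minimal spanning forest of~$U$. This forest
thus has expected degree $2+2\bone(\Gamma)$, the same as the free
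uniform spanning forest.

We end with a consequence that Jaikin-Zapirain established for sofic
groups~\cite{jaikin}. The argument here uses no finite approximations.

\begin{cor}\label{cor:galois}
  Let $\Gamma$ be a countable group with the Haagerup property, and
  let $A$ be a matrix over~$\C[\Gamma]$.
  \begin{enumerate}
  \item For every field automorphism~$\sigma$ of~$\C$, the matrices
    $A$ and $\sigma(A)$ have the same von Neumann rank.
  \item If $A$ is an $n\times n$-matrix with algebraic coefficients,
    then all its eigenvalues on $\ell^2(\Gamma)^n$ are algebraic.
  \end{enumerate}
\end{cor}
\begin{proof}
  The rank of~$A$ is $\dim\overline V$, where $V$ is the
  $\C[\Gamma]$-module generated by the rows of~$A$. The elements of
  $V$ and of~$\sigma(V)$ have the same supports, and hence the same
  summits. So (1) follows from Theorem~\ref{linthm}.

  Suppose that in~(2) there is a transcendental eigenvalue~$\lambda$.
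  For every $k\in\N$, some automorphism of~$\C$ fixes all algebraic
  numbers and maps $\lambda$ to~$\lambda+k$. By~(1), the eigenspaces
  of the numbers $\lambda+k$ all have the same positive dimension.
  This is impossible: eigenspaces are linearly independent, so their
  dimensions add up to at most~$n$.
\end{proof}

\end{document}
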